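\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\C}{\mathbb C}
\newcommand{\B}{\mathbb B}

\begin{document}
\title[Finite inner sequences]{Finite inner sequences and
submodules of finite rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that in dimension $d\geq2$, a nonzero closed submodule of the
free Hilbert module $H^2$ has finite rank only if it has finite
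codimension. No grading or algebraic hypothesis is made. This answers a
question of Arveson, and we obtain the corresponding result in every
multiplicity. More generally, a finite inner sequence of multiplier
norm one must consist of rational functions.

The value one is critical. For every $k$ we construct nonrational proper
holomorphic maps between balls that are $C^k$ up to the boundary and have
multiplier norm arbitrarily close to one. In particular, the smoothness
assumed in Forstneri\v c's rationality theorem cannot be replaced by any
finite amount that is independent of the codimension.
\end{abstract}
\maketitle

\section{Introduction}

The purpose of this paper is to determine how much of the theory of inner
functions survives in several variables when one insists on finite
multiplicity. In one variable, every nonzero invariant subspace of the
shift is the range of a single inner function. An invariant subspace of
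the $d$-shift requires a sequence of multipliers, and the least possible
length of that sequence is the rank of its defect operator. Arveson
showed that for $d\geq 2$ the rank is infinite in all nontrivial
{\em graded} cases. This was his reason for replacing minimal dilations
with free covers in \cite{arvFree}.

We prove that the same is true for all invariant subspaces
(Theorem \ref{thmA}). We then show that every finite inner sequence that
defines a contraction is rational, whether or not it comes from an
invariant subspace (Theorem \ref{thmB}).

One might suspect that such rigidity is caused by the boundary regularity
of multipliers, since sufficiently smooth proper maps between balls are
rational. It has long been asked whether some fixed degree of smoothness
suffices for that conclusion in all codimensions. Our third result shows
that none does (Theorem \ref{thmC}).

The results are stated in Section \ref{S:results}, where we also discuss
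earlier work. They are proved in the three sections that follow, which
are almost independent of one another.

\section{Statement of results}\label{S:results}

Throughout, $d\geq2$ is finite, $\B_d$ is the open unit ball of $\C^d$,
and $\sigma$ is normalized surface measure on $\partial\B_d$. We write
$H^2$ for the Drury--Arveson space, whose reproducing kernel is
$k_w(z)=(1-\langle z,w\rangle)^{-1}$. A {\em free} Hilbert module is a
space $H^2\otimes C$, where $C$ is a Hilbert space, on which the
polynomials act by way of the coordinate multiplications
$S_1,\dots,S_d$. Bounded homomorphisms of free modules are
multiplications by bounded holomorphic operator functions, and we use the
same letter for the operator and the function.

Let $E_n$ be the projection onto the homogeneous polynomials of degree
$n$, and put
$$
q_n=\binom{n+d-1}{d-1},\qquad \phi(X)=S_1XS_1^*+\cdots+S_dXS_d^*.
$$
We will use the following standard formulas (see \cite{arvSub}):
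\begin{equation}\label{shift}
\phi(\mathbf 1)=\mathbf 1-E_0,\quad
\sum_{i}S_i^*S_i=\sum_n\frac{n+d}{n+1}E_n,\quad
S_1^*S_1-S_1S_1^*\leq\sum_n\frac{E_n}{n+1}.
\end{equation}
A homogeneous scalar polynomial $h$ of degree $n$ has multiplier norm
$\|h\|_{H^2}$, and
\begin{equation}\label{sphere}
\|h\|_{H^2}^2=q_n\int|h|^2\,d\sigma .
\end{equation}

The {\em rank} of a Hilbert module defined by a $d$-contraction
$(T_1,\dots,T_d)$ is the rank of its defect operator
$\Delta=(\mathbf 1-\sum_iT_iT_i^*)^{1/2}$. This applies to a closed
submodule $M$ of a free module, with $T_i=S_i|_M$.

\begin{thm}\label{thmA}
Let $C$ be any Hilbert space. A closed submodule $M\subseteq H^2\otimes C$
has finite rank if, and only if, there is a finite-dimensional subspace
$C_0\subseteq C$ such that $M$ is a subspace of finite codimension in
$H^2\otimes C_0$.

In particular, a nonzero closed submodule of $H^2$ has finite rank if,
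and only if, it has finite codimension.
\end{thm}

\begin{rem}[Arveson's Question]
The last assertion was proved for graded submodules in \cite{arvCurv},
where the question of the general case was raised. Guo \cite{guo} treated
submodules generated by polynomials, and to our knowledge the general
case has remained open. For related questions in infinitely many
variables see \cite{wzz}.

We will see that finite rank forces the commutators $[P_M,S_i]$ to have
finite rank. By the recent proofs of the Arveson--Douglas conjecture
\cite{bd}, \cite{dft}, these commutators belong to a Schatten class for
every graded submodule of $H^2\otimes\C^r$. Thus nothing like
Theorem \ref{thmA} holds with ``compact'' in place of ``finite rank''.
\end{rem}

Theorem \ref{thmA} tells us exactly when the resolutions provided by
dilation theory have terms of finite multiplicity. A pure Hilbert module
$H$ has a minimal dilation, namely the coisometric homomorphism
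\begin{equation}\label{dil}
H^2\otimes\overline{\Delta H}\to H,\qquad
f\otimes\zeta\mapsto f\cdot\Delta\zeta
\end{equation}
(see \cite{arvSub}). Its kernel is again pure, and iteration gives an
exact sequence
\begin{equation}\label{res}
\cdots\longrightarrow H^2\otimes C_3\longrightarrow H^2\otimes C_2
\longrightarrow H^2\otimes C_1\longrightarrow H\longrightarrow0 .
\end{equation}
It is observed in \cite{arvFree} that the $C_j$ are typically
infinite-dimensional, and Douglas, Foias and Sarkar \cite{dfs} proved
that (\ref{res}) terminates only in trivial cases.

\begin{cor}\label{corA}
Let $H$ be a pure Hilbert module that is not unitarily equivalent to a
free one. Then $\dim C_j=\infty$ for every $j\geq3$. Moreover,
$\dim C_2<\infty$ if, and only if, $H$ is the orthogonal direct sum of a
free module (possibly zero) and a finite-dimensional module.
\end{cor}

We turn now from submodules to boundary values.

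\begin{defn}
Let $m$ and $r$ be positive integers. A bounded homomorphism
$\Theta:H^2\otimes\C^m\to H^2\otimes\C^r$ is called {\em inner} if its
radial limits satisfy $\Theta(\zeta)\Theta(\zeta)^*=\mathbf 1$ for almost
every $\zeta\in\partial\B_d$.
\end{defn}

When $r=1$ this is a finite {\em inner sequence} of multipliers
$\theta_1,\dots,\theta_m$, with $\sum_j|\theta_j|^2=1$ almost everywhere
on the sphere. Every nonzero submodule of $H^2$ of rank $m$ is the range
of an inner sequence of length $m$ for which $\Theta$ is a partial
isometry \cite{arvCurv}, \cite{mt}, \cite{grs}. We emphasize that our
definition does not require $\Theta$ to be a partial isometry, or even to
have closed range.

\begin{thm}\label{thmB}
Let $\Theta:H^2\otimes\C^m\to H^2\otimes\C^r$ be inner, with
$\|\Theta\|\leq1$. Then $\mathbf 1-\Theta\Theta^*$ has finite rank and
$\Theta$ is a rational function.

If $r=1$ and $m\leq q_n$, then
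$\rank(\mathbf 1-\Theta\Theta^*)\leq\binom{n+d-1}{d}$. The same number
bounds the codimension of every nonzero submodule of $H^2$ of rank at
most $q_n$.
\end{thm}

Both bounds are attained. The $q_n$ normalized monomials of degree $n$
form an inner sequence with
$\mathbf 1-\Theta\Theta^*=E_0+\cdots+E_{n-1}$, and its range is a
submodule of rank $q_n$.

The last theorem shows that the hypothesis $\|\Theta\|\leq1$ cannot be
relaxed to $\|\Theta\|\leq1+\epsilon$, even for functions with many
continuous derivatives.

\begin{thm}\label{thmC}
For every $d\geq2$ and $k\geq1$ there is an integer $N$ and a proper
holomorphic map $\Theta:\B_d\to\B_N$ that is of class $C^k$ on the closed
ball and is not rational.

With $N$ fixed, $\Theta$ can be chosen to be an embedding whose
components are multipliers of $H^2$, and which is arbitrarily close to
the linear map $z\mapsto(z,0)$ in both the $C^k$ norm and the multiplier
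norm.
\end{thm}

\begin{rem}[Relation to Proper Maps Between Balls]
Forstneri\v c \cite{for89} proved that a proper holomorphic map
$\B_d\to\B_N$ is rational if it is of class $C^{N-d+1}$ up to the
boundary. Hence $N\geq k+d$ in Theorem \ref{thmC}; we make no attempt to
find the least $N$. In small codimension two derivatives suffice
\cite{huang}. The problem of whether a fixed number of derivatives
suffices in all codimensions is discussed in \cite{for93} and
\cite{huang}. Nonrational proper maps that are continuous on the closed
ball were constructed by L{\o}w \cite{low}, Dor \cite{dor} and others.
We know of no earlier example of class $C^1$.
\end{rem}

\section{Submodules of Finite Rank}\label{S:rank}

Theorem \ref{thmA} rests on the following property of the $d$-shift,
which has no counterpart in one variable.

\begin{prop}\label{propComm}
Let $X$ be a self-adjoint operator on $H=H^2\otimes C$ such that
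$S_iX-XS_i$ has finite rank for $i=1,\dots,d$. Then there is an
$X_0\in\mathcal B(C)$ such that $X-\mathbf 1\otimes X_0$ has finite rank.
\end{prop}

\begin{proof}
For an operator $Y$ write $D_iY=S_iY-YS_i$. We claim first that there are
a nonzero polynomial $p$ and a finite rank operator $Y$ such that
\begin{equation}\label{cob}
D_i(p(S)X-Y)=0,\qquad i=1,\dots,d.
\end{equation}
Identify the finite rank operators with the algebraic tensor product
$H\otimes H'$, where $H'$ is the dual of $H$. There
$D_i=z_i\otimes1-1\otimes a_i$, where the commuting operators $a_i$ are
defined on $H'$ by $a_i\ell=\ell\circ S_i$. The elements $b_i=D_iX$ of
$H\otimes H'$ satisfy $D_ib_j=D_jb_i$.

Let $\mathcal R=\C[z_1,\dots,z_d]$. All the $b_i$ belong to
$U\otimes H'$, for some finitely generated algebraic
$\mathcal R$-submodule $U\subseteq H$. Since $U$ is torsion-free, it can
be embedded in a free module $\mathcal R^l$ in such a way that
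$p\mathcal R^l\subseteq U$ for some polynomial $p\neq0$. Now
$\mathcal R^l\otimes H'$ is the space of polynomials with coefficients in
$V=\C^l\otimes H'$. The linear map
$$
\pi(z^\alpha v)=(z-a)^\alpha v,\qquad v\in V,
$$
is a bijection of this space, with inverse
$z^\alpha v\mapsto(z+a)^\alpha v$, and $\pi z_i=D_i\pi$. Hence the
polynomials $b_i'=\pi^{-1}b_i$ satisfy $z_ib_j'=z_jb_i'$. From
$z_2b_1'=z_1b_2'$ we find that $b_1'=z_1y$ for some $y$, and then
$b_j'=z_jy$ for every $j$. Thus $b_j=D_j\pi y$. The element
$Y=(p\otimes1)\pi y$ lies in $U\otimes H'$, so it is a finite rank
operator, and $D_jY=p(S)b_j$. This proves (\ref{cob}).

It follows that $p(S)X-Y$ is multiplication by a holomorphic function
$\Psi:\B_d\to\mathcal B(C)$. Fix $c\in C$ and let
$\xi_z=\|k_z\|^{-1}k_z\otimes c$. Then
$$
\langle\Psi(z)c,c\rangle=p(z)\langle X\xi_z,\xi_z\rangle
-\langle Y\xi_z,\xi_z\rangle .
$$
Here $\langle X\xi_z,\xi_z\rangle$ is real, and the last term tends to
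zero as $|z|\to1$ because $\xi_z\to0$ weakly. Choose
$e\in\partial\B_d$ and $\delta>0$ so that $p$ has no zeros on the closure
of the cap $\{z\in\B_d:\re\langle z,e\rangle>1-\delta\}$. The function
$h=\langle\Psi c,c\rangle/p$ is holomorphic on the cap, and $\im h$ tends
to zero at the sphere. The cap is a union of slices
$\langle z,e\rangle=\text{const}$, each of which is a ball of dimension
$d-1\geq1$ with boundary in the sphere. By the maximum principle
$\im h=0$, so $h$ is constant.

By analytic continuation and polarization, $\Psi=pX_0$ for some
$X_0\in\mathcal B(C)$. Thus $p(S)(X-\mathbf 1\otimes X_0)=Y$, and the
assertion follows because $p(S)$ is injective.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
Let $P$ be the projection onto $M$, and extend the defect operator of $M$
by zero on $M^\perp$. By (\ref{shift}),
\begin{equation}\label{defect}
\Delta^2=P-\phi(P)=PE_0P+\sum_i(PS_iP^\perp)(PS_iP^\perp)^*.
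\end{equation}
Suppose $\Delta$ has finite rank. Then so do $PE_0$ and the operators
$PS_iP^\perp=PS_i-S_iP$. By Proposition \ref{propComm},
$P-\mathbf 1\otimes P_0$ has finite rank for some $P_0\in\mathcal B(C)$.
An operator $\mathbf 1\otimes Z$ has finite rank only when $Z=0$, so
$P_0$ is a projection. Its range $C_0$ is finite-dimensional because
$(\mathbf 1\otimes P_0)E_0$ has finite rank.

The image of $M$ under $\mathbf 1\otimes P_0^\perp$ is a
finite-dimensional submodule of a torsion-free module, and is therefore
zero. So $M\subseteq H^2\otimes C_0$, and its codimension there is the
rank of $\mathbf 1\otimes P_0-P$.

Conversely, if $P=\mathbf 1\otimes P_0-Q$ where $P_0$ and $Q$ have finite
rank, then $P-\phi(P)=(\mathbf 1\otimes P_0)E_0-Q+\phi(Q)$ has finite
rank.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corA}]
Let $M_0=H$ and let $M_j$ be the kernel of the minimal dilation
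$H^2\otimes C_j\to M_{j-1}$, so that $\dim C_{j+1}$ is the rank of $M_j$.
If this rank is finite, Theorem \ref{thmA} shows that
$M_{j-1}\cong(H^2\otimes C_j)/M_j$ is the direct sum of a free module and
a finite-dimensional one. The converse holds because (\ref{dil}) respects
direct sums. For $j=1$ this is the assertion about $C_2$.

By hypothesis $M_1\neq0$. Let $j\geq2$, and suppose that $M_{j-1}\neq0$
while $M_j$ has finite rank. Being torsion-free, $M_{j-1}$ is then
unitarily equivalent to a nonzero free module. So it contains a vector
$\xi\neq0$ with $\sum_i\|S_i\xi\|^2=d\|\xi\|^2$, and by (\ref{shift})
such a vector is a constant function. But the kernel of (\ref{dil})
contains no nonzero constants. It follows by induction that $M_j$ has
infinite rank for all $j\geq2$.
\end{proof}

\section{Rationality of Contractive Inner Homomorphisms}\label{S:rat}

Let $\Theta$ be as in Theorem \ref{thmB}. We work on $H^2\otimes\C^r$
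with the positive operators
$$
A=\mathbf 1-\Theta\Theta^*,\qquad B=\Theta E_0\Theta^*,
$$
the second of which has rank at most $m$. By (\ref{shift}),
\begin{equation}\label{AB}
A+B=E_0+\phi(A).
\end{equation}
Let $\mathcal Q$ be the closure of the range of $A$, let $\mathcal F$ be
the range of $B$, and let $Q$ and $Q_+$ be the projections onto
$\mathcal Q$ and $\mathcal Q+\mathcal F$. Since $S_iAS_i^*\leq A+B$, we
have
\begin{equation}\label{almost}
S_i\mathcal Q\subseteq\mathcal Q+\mathcal F,\qquad \dim\mathcal F\leq m.
\end{equation}
We have no such information about $S_i^*\mathcal Q$, so Proposition
\ref{propComm} does not apply. Instead, we will estimate the
self-commutator of the compression of $S_1$ to $\mathcal Q$ from above
and from below.

\begin{lem}\label{lemUp}
Let $T=QS_1|_{\mathcal Q}$. There is a positive operator $D$ with
$T^*T-TT^*\leq D$ and $\tr D\leq2m$.
\end{lem}

\begin{proof}
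Put $\tau_n(X)=\tr(XE_n)/q_n$. Since $q_{n+1}/q_n=(n+d)/(n+1)$, formula
(\ref{shift}) gives
\begin{equation}\label{tau}
\tau_0(\phi(X))=0,\qquad\tau_{n+1}(\phi(X))=\tau_n(X).
\end{equation}
From (\ref{AB}) we obtain $\tau_n(A)=r-\sum_{l\leq n}\tau_l(B)$. By
(\ref{sphere}),
$$
\sum_{l=0}^\infty\tau_l(B)=
\int\tr\Theta(\zeta)\Theta(\zeta)^*\,d\sigma(\zeta)=r .
$$
Hence $\tau_n(A)\to0$.

We claim that the numbers $b_n=\tr(QE_n)$ are at most $m$. Fix $t>0$ and
let $f(x)=x/(t+x)$. This function is operator monotone on $[0,\infty)$
and vanishes at $0$, so Hansen's inequality \cite{hansen} asserts that
$Vf(X)V^*\leq f(VXV^*)$ for every $X\geq0$ and every contraction $V$.
Taking for $V$ the row $(S_1,\dots,S_d)$, we find that
$$
\phi(f(A))\leq f(\phi(A))\leq f(A+B)=f(A)+F,
$$
where $F=t(t+A)^{-1}-t(t+A+B)^{-1}$. We have $0\leq F\leq\mathbf 1$ and
$\rank F\leq m$, so $\tr F\leq m$. By (\ref{tau}),
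$$
\tau_n(f(A))\leq\tau_{n+1}(f(A))+\tau_{n+1}(F).
$$
Since $\tau_l(f(A))\leq\tau_l(A)/t\to0$, iteration gives
$$
\tau_n(f(A))\leq\sum_{l>n}\tau_l(F)\leq m/q_n .
$$
As $t\downarrow0$, $f(A)$ increases to $Q$, and the claim follows.

By (\ref{almost}) the operator $Q_+-\phi(Q)$ is positive, and by
(\ref{tau}),
$$
\sum_{l\leq n}\tr\big((Q_+-\phi(Q))E_l\big)
\leq m+\sum_{l\leq n}b_l-\sum_{l<n}\frac{l+d}{l+1}\,b_l
\leq2m-(d-1)\sum_{l<n}\frac{b_l}{l+1}.
$$
Since $d\geq2$, we conclude that
\begin{equation}\label{tr}
\tr(Q_+-\phi(Q))+\sum_{l=0}^\infty\frac{b_l}{l+1}\leq2m.
\end{equation}
Finally,
\begin{align*}
T^*T-TT^*&\leq Q(S_1^*S_1-S_1S_1^*)Q+QS_1Q^\perp S_1^*Q\\
&\leq Q\Big(\sum_l\frac{E_l}{l+1}\Big)Q+Q(Q_+-\phi(Q))Q,
\end{align*}
and by (\ref{tr}) the right side has trace at most $2m$.
\end{proof}

The estimate from below is an elementary form of an inequality of Berger
for hyponormal operators (see \cite{bs}, \cite{berger}). We include a
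proof.

\begin{lem}\label{lemLow}
Let $T$ be a bounded operator with $T^*T-TT^*\leq D$, where $D\geq0$. Let
$x_1,\dots,x_q$ be holomorphic vector functions on the disk
$|\lambda-\lambda_0|<\rho$ that are linearly independent at $\lambda_0$
and satisfy $T^*x_j(\lambda)=\lambda x_j(\lambda)$. Then
$\tr D\geq q\rho^2$.
\end{lem}

\begin{proof}
We may assume that $\lambda_0=0$ and $\tr D<\infty$. Write
$x_j(\lambda)=\sum_nx_{j,n}\lambda^n$. Then $T^*x_{j,0}=0$ and
$T^*x_{j,n+1}=x_{j,n}$, so the vectors $x_{j,n}$ are linearly
independent. Let $P_n$ be the projection onto
$X_n=\operatorname{span}\{x_{j,l}:l\leq n\}$, let
$L_n=X_n\ominus X_{n-1}$, and let $y_{j,n}$ be the component of $x_{j,n}$
in the $q$-dimensional space $L_n$. Since $T^*X_n\subseteq X_{n-1}$, the
compression $W_n:L_{n+1}\to L_n$ of $T^*$ sends $y_{j,n+1}$ to $y_{j,n}$.
For the same reason,
$$
\tr D\geq\|TP_n\|_2^2-\|T^*P_n\|_2^2=\|P_n^\perp TP_n\|_2^2
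\geq\|W_n\|_2^2\geq q|\det W_n|^{2/q},
$$
where $\|\cdot\|_2$ is the Hilbert--Schmidt norm.

Let $v_n>0$ be the square root of the Gram determinant of
$y_{1,n},\dots,y_{q,n}$. Then $v_n=|\det W_n|v_{n+1}$, so that
$v_0\leq(\tr D/q)^{nq/2}v_n$. For every $\rho'<\rho$ we have
$v_n\leq\prod_j\|x_{j,n}\|=O((\rho')^{-nq})$. Hence
$\tr D/q\geq(\rho')^2$.
\end{proof}

The sharp bounds come from a theorem of Macaulay \cite{mac}: among all
sets of monomials of a given degree and cardinality, the initial
lexicographic segment has the fewest multiples in the next degree.

\begin{lem}\label{lemMac}
Let $V\subseteq H^2$ be a finite-dimensional subspace such that
$\dim(V+z_1V+\cdots+z_dV)\leq\dim V+q_n$. Then
$\dim V\leq\binom{n+d-1}{d}$.
\end{lem}

\begin{proof}
Fix a monomial order, and assign to each nonzero function the least
exponent occurring in its Taylor series. The set $I$ of exponents arising
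from $V$ has $\dim V$ elements, and $V+\sum_iz_iV$ gives rise to all the
exponents in $I^+=I+\{0,e_1,\dots,e_d\}$. Thus $|I^+|-|I|\leq q_n$.

Homogenize with an extra variable, placed first in the lexicographic
order. By Macaulay's theorem, the inequality persists when $I$ is
replaced by a set of the same cardinality consisting of all exponents of
degree less than some $l$, together with a nonempty set $L$ of exponents
of degree $l$. If $\dim V>\binom{n+d-1}{d}$, then $l\geq n$. The set
$L+\{e_1,e_2\}$ has more elements than $L$, and we reach the
contradiction $|I^+|-|I|>(q_l-|L|)+|L|\geq q_n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
Suppose that $\mathcal Q$ is infinite-dimensional, and put $\nu=33m$. By
(\ref{almost}), the conditions
$$
z_2g\in\mathcal Q,\quad z_2^2g\in\mathcal Q,\quad\dots,\quad
z_2^\nu g\in\mathcal Q,
$$
imposed successively on $g\in\mathcal Q$, each have codimension at most
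$m$. So some $g\neq0$ satisfies all of them. Choose $c\in\C^r$ so that
$h=\langle g(\cdot),c\rangle$ is not zero. Then choose
$u_0,\dots,u_\nu\in\C^{d-1}$, of norm less than $1/2$ and with distinct
first coordinates $t_0,\dots,t_\nu$, so that none of the functions
$h(\cdot,u_j)$ vanishes identically. The vectors
$$
\xi_j(\lambda)=k_{(\bar\lambda,u_j)}\otimes c,\qquad|\lambda|<1/2,
$$
depend holomorphically on $\lambda$, and
$S_1^*\xi_j(\lambda)=\lambda\xi_j(\lambda)$. The matrix
$$
\langle z_2^lg,\xi_j(\lambda)\rangle=t_j^l\,h(\bar\lambda,u_j),
\qquad0\leq j,l\leq\nu,
$$
is invertible for $\lambda$ outside a discrete set. For such $\lambda$
the vectors $Q\xi_j(\lambda)$ are linearly independent.

The operator $Z=QS_1^*Q^\perp$ has rank at most $m$ by (\ref{almost}),
and
$$
T^*Q\xi_j(\lambda)=\lambda Q\xi_j(\lambda)-Z\xi_j(\lambda).
$$
The condition $\sum_j\gamma_j(\lambda)Z\xi_j(\lambda)=0$ is a system of
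at most $m$ linear equations with holomorphic coefficients. Cramer's
rule, applied to a largest minor that is not identically zero, provides
$q=\nu+1-m$ solutions $\gamma$ that are holomorphic on $|\lambda|<1/2$
and linearly independent outside a discrete set. The corresponding
vectors $\sum_j\gamma_j(\lambda)Q\xi_j(\lambda)$ are eigenvectors of
$T^*$ for the eigenvalue $\lambda$, and they are linearly independent at
some $\lambda_0$ with $|\lambda_0|<1/4$. Lemmas \ref{lemUp} and
\ref{lemLow} now give $q/16\leq2m$, whereas $q=32m+1$. Hence $A$ has
finite rank.

Rationality follows by the usual realization argument (see \cite{btv}).
There is a holomorphic matrix function $G$ of finite size such that
$$
\mathbf 1-\Theta(z)\Theta(w)^*=(1-\langle z,w\rangle)G(z)G(w)^*.
$$
The block rows $X=(\mathbf 1,z_1G,\dots,z_dG)$ and $Y=(\Theta,G)$ satisfy
$X(z)X(w)^*=Y(z)Y(w)^*$, so $Y=XU$ for a constant matrix $U$. In
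particular $G=U_0+G\sum_iz_iU_i$ with constant matrices $U_i$. Thus
$G=U_0(\mathbf 1-\sum_iz_iU_i)^{-1}$ near the origin, and it follows that
$X$ and $\Theta$ are rational.

The bound on the rank follows from (\ref{almost}) and Lemma
\ref{lemMac}. If $M\subseteq H^2$ is a nonzero submodule of rank at most
$q_n$, then $V=M^\perp$ is finite-dimensional by Theorem \ref{thmA}, and
$S_iV\subseteq V+\Delta M$ by (\ref{defect}). So Lemma \ref{lemMac}
applies in this case as well.
\end{proof}

\begin{rem}[Partial Isometries]
Let $\Theta:H^2\otimes\C^m\to H^2\otimes C$ be any partially isometric
homomorphism. Its range is a submodule with
$\Delta^2=\Theta E_0\Theta^*$, and so has finite codimension in
$H^2\otimes C_0$ for some finite-dimensional $C_0$. The realization
argument then shows that $\Theta$ is rational. No hypothesis on boundary
values is needed here.
\end{rem}

\section{Existence of Smooth Nonrational Maps}\label{S:maps}

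We now prove Theorem \ref{thmC}. The map will be the sum of a series of
polynomials whose degrees grow geometrically, and whose sup norms
decrease at a much faster geometric rate. At each stage, the amount by
which the partial sum falls short of the sphere is written as a constant
plus a sum of squared moduli of polynomials. The number of squares is
not under control, and the main step is to compress them into a fixed
number of coordinates.

The idea of adding peak functions in directions orthogonal to the given
map is due to L{\o}w \cite{low} and Forstneri\v c \cite{for86}. Here the
directions are orthogonal to a jet of high order. The exchange of
codimension for smoothness is in the spirit of the work of Nash
\cite{nash} and K\"all\'en \cite{kallen} on isometric embeddings.

By a {\em vector polynomial} we mean a holomorphic polynomial map $X$
from $\C^d$ to a Hilbert space. We write $|X|$ for its pointwise norm and
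$\|X\|_\infty$ for the maximum of $|X|$ on $\partial\B_d$. The maximum
principle on lines through the origin gives Bernstein's inequality
\begin{equation}\label{bern}
|X(z)|\leq\max(1,|z|)^{\deg X}\|X\|_\infty,\qquad z\in\C^d.
\end{equation}

\subsection{Sums of Squares}
For a real function $f$ on $\partial\B_d$ and an integer $m\geq1$, let
$$
\|f\|_{(m)}=\inf\|X\|_\infty\|Y\|_\infty,
$$
the infimum being taken over all vector polynomials $X,Y$ of degree at
most $m$ such that $f=\re\langle X,Y\rangle$ on $\partial\B_d$. By
rescaling and forming direct sums one sees that $\|\cdot\|_{(m)}$ is
subadditive. It obviously dominates the sup norm.

The following lemma is related to the positivity theorems of Quillen
\cite{quillen} and Catlin and D'Angelo \cite{cd}. The point for us is
that the degree increases only by a constant factor.

\begin{lem}\label{lemSOS}
If $c$ is a constant and $\|f\|_{(m)}<3^{-d}c$, then $c+f=|G|^2$ on
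$\partial\B_d$ for some vector polynomial $G$ of degree at most $3m$.
\end{lem}

\begin{proof}
We have $\re\langle X,Y\rangle=|(X+Y)/2|^2-|(X-Y)/2|^2$. After rescaling,
it is therefore enough to represent $3^d-|Y|^2$ in the required form when
$Y=(y_1,\dots,y_l)$ has degree at most $m$ and $\|Y\|_\infty\leq1$.

Consider the projections $E=E_m+\cdots+E_{2m}$ and
$E'=E_m+\cdots+E_{3m}$ on $H^2$. The map $(h_i)\mapsto\sum_iy_ih_i$
carries $(EH^2)^l$ into $E'H^2$, and it is contractive for the norms of
$L^2(\sigma)$. By (\ref{sphere}), the square of its norm relative to
$H^2$ is at most $q_{3m}/q_m\leq3^{d-1}$. Hence
$$
3^{d-1}E'-\sum_iy_i(S)\,E\,y_i(S)^*
$$
is a positive operator supported in $E'H^2$. Writing it as a sum of
positive rank one operators and passing to kernels, we obtain a vector
polynomial $g$ of degree at most $3m$ with
$$
3^{d-1}\sum_{j=m}^{3m}|z|^{2j}-|Y(z)|^2\sum_{j=m}^{2m}|z|^{2j}
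=|g(z)|^2 .
$$
Restrict to the sphere, divide by $m+1$, and add the positive constant
$3^d-3^{d-1}(2m+1)/(m+1)$.
\end{proof}

\subsection{Jets}
Let $a,z\in\partial\B_d$ and write $z=a+\zeta a+v$ with $v\perp a$. Put
$$
r(z,a)=|1-\langle z,a\rangle|=|\zeta|,
$$
and note that $|v|^2=1-|1+\zeta|^2\leq2r(z,a)$. For a vector polynomial
$X$ and an integer $K\geq1$, expand
$$
X(a+t^2\zeta a+tv)=\sum_lc_lt^l,\qquad\text{and set}\qquad
\mathcal T_{K,a}X(z)=\sum_{l<2K}c_l .
$$
The map $\mathcal T_{K,a}$ is linear in $X$, and $\mathcal T_{K,a}X(z)$
belongs to the space
$$
J_K(X,a)=\operatorname{span}\{\partial^\beta X(a):|\beta|<2K\}.
$$
These spaces increase with $K$, and $\dim J_K(X,a)\leq(2K)^d$.

\begin{lem}\label{lemJet}
If $n\geq 1$ and $\deg X\leq n$, then for all $a,z\in\partial\B_d$,
$$
|X(z)-\mathcal T_{K,a}X(z)|\leq
\Big(\frac{90\,n\,r(z,a)}{K}\Big)^K\|X\|_\infty .
$$
\end{lem}

\begin{proof}
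We may assume that $\|X\|_\infty=1$ and $r=r(z,a)>0$. Let
$\rho^2=K/(nr)$. For $|t|=\rho$,
$$
|a+t^2\zeta a+tv|^2\leq(1+K/n)^2+2K/n\leq(1+2K/n)^2 .
$$
So (\ref{bern}) and Cauchy's estimate give $|c_l|\leq e^{2K}\rho^{-l}$.
If $\rho\geq2$, then $\sum_{l\geq2K}|c_l|\leq2e^{2K}\rho^{-2K}$. If
$\rho<2$, then each of $|X(z)|,|c_0|,\dots,|c_{2K-1}|$ is at most
$e^{2K}(2/\rho)^{2K}$. In either case the left side of the asserted
inequality is at most $(2K+1)(4e^2)^K\rho^{-2K}$. It remains to note that
$2K+1\leq3^K$ and $12e^2<90$.
\end{proof}

\subsection{Compression to a Fixed Number of Coordinates}
In the next result it is essential that $A$ and $L$ do not depend on
$\eta$, and that $N$ does not depend on $n$.

\begin{prop}\label{propComp}
Let $p\geq1$ be an integer. There are integers $A,L\geq1$, depending only
on $d$ and $p$, such that for every $\eta>0$ there is an integer $N$ with
the following property.

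Let $n\geq1$, and let $\Phi$ and $G$ be vector polynomials of degree at
most $n$. Assume that $\|G\|_\infty\leq1$, that $\Phi$ has values in
$\C^N$, and that
\begin{equation}\label{flat}
\dist\big(\Phi(z),J_K(\Phi,a)\big)\leq
\Big(\frac{90\,n\,r(z,a)}{K}\Big)^K,
\qquad a,z\in\partial\B_d,\quad K\geq p.
\end{equation}
Then there is a polynomial $\Psi:\C^d\to\C^N$, all of whose terms have
degree between $2n$ and $Ln$, such that
$$
\|\Psi\|_\infty\leq A\|G\|_\infty,\qquad
\big\|\,|\Phi+\Psi|^2-|\Phi|^2-|G|^2\,\big\|_{(Ln)}<\eta .
$$
\end{prop}

\begin{proof}
Put $s=2p+2d+2$ and $L=2s+5$. The letter $C$ will denote constants that
depend only on $d$ and $p$, and all points will lie on the sphere.

{\em Step 1: A partition of unity.}
The function $\varrho(z,w)=(n\,r(z,w))^{1/2}$ is a metric on
$\partial\B_d$, and a ball of radius $t\leq\sqrt{2n}$ has measure
comparable to $t^{2d}n^{-d}$ \cite[\S5.1]{rudin}. The weight
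$\omega=1+\varrho$ satisfies
\begin{equation}\label{peetre}
\omega(x,y)\leq\omega(x,z)\,\omega(z,y).
\end{equation}
Let $\mathcal N$ be a maximal set of points at mutual distance at least
$1$. Partition the sphere into Borel sets $\Omega_a$, $a\in\mathcal N$,
with $\Omega_a$ contained in the ball of radius $1$ about $a$. By
comparing measures, we see that a ball of radius $t$ contains at most
$C(1+t)^{2d}$ points of $\mathcal N$. Therefore
\begin{equation}\label{sum}
\sum_{a\in\mathcal N}\omega(z,a)^{-2d-1}\leq C .
\end{equation}

Consider the polynomial
$$
\psi(\lambda)=\lambda^{2n}
\Big(\frac{1+\lambda+\cdots+\lambda^{n-1}}{n}\Big)^s .
$$
On the closed unit disk $|\psi(\lambda)|\leq\min(1,2/(n|1-\lambda|))^s$,
so $|\psi(\langle z,w\rangle)|\leq C\omega(z,w)^{-2s}$. Also $\psi(1)=1$
and $|\psi'|\leq(s+2)n$ on the disk, so
$|\psi(\langle z,w\rangle)|\geq1/2$ when $\varrho(z,w)^2\leq1/(2s+4)$.
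Hence the number
$$
\gamma=\int|\psi(\langle z,w\rangle)|^2\,d\sigma(w),
$$
which is independent of $z$ by unitary invariance, is at least
$n^{-d}/C$. Define vector polynomials $\chi_a$ by
$$
\chi_a(z)=\gamma^{-1/2}\psi(\langle z,\cdot\rangle)
\in L^2(\Omega_a,\sigma).
$$
Their terms have degrees between $2n$ and $(s+2)n$, and on the sphere
\begin{equation}\label{part}
\sum_a|\chi_a|^2=1,\qquad|\chi_a(z)|\leq C\omega(z,a)^{-2s}.
\end{equation}
The polynomials $X_a=\chi_a\otimes G$ have degree at most $(s+3)n$, and
\begin{equation}\label{Xa}
\sum_a|X_a|^2=|G|^2,\qquad
|X_a(z)|\leq C\|G\|_\infty\,\omega(z,a)^{-2s}.
\end{equation}

{\em Step 2: Local approximation.}
Let $R>1$ be a number to be specified at the end, and choose $K\geq p$ so
large that
$$
\big(90(s+3)R^2/K\big)^K\leq R^{-2s}.
$$
Let $Y_a$ be the orthogonal projection of $X_a$ onto $J_K(X_a,a)$, and
let $\Phi_a$ be the projection of $\Phi$ onto $J_K(\Phi,a)^\perp$. These
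are again vector polynomials. We claim that
\begin{equation}\label{loc}
|X_a(z)-Y_a(z)|\leq\frac CR\,\omega(z,a)^{1-2s},\qquad
|\Phi_a(z)|\leq\frac CR\,\omega(z,a)^{2p+1}.
\end{equation}
When $\omega(z,a)\leq R$, both left sides are at most $CR^{-2s}$, by
Lemma \ref{lemJet} and (\ref{flat}) respectively. When $\omega(z,a)>R$,
the first inequality follows from (\ref{Xa}). The second follows from the
bound $|\Phi_a(z)|\leq C\omega(z,a)^{2p}$, which holds by (\ref{flat})
with $p$ in place of $K$, since $J_p(\Phi,a)\subseteq J_K(\Phi,a)$.

{\em Step 3: Definition of $\Psi$.}
Choose linear isometries $U_a:J_K(X_a,a)\to\C^N$, one after another, so
that the range of $U_a$ is orthogonal to $J_K(\Phi,a)$ and to the range
of every previously chosen $U_b$ with $\varrho(a,b)\leq R$. This is
possible provided that
\begin{equation}\label{N}
N\geq C(1+R)^{2d}(2K)^d .
\end{equation}
Put $\Psi_a=U_aY_a$ and $\Psi=\sum_a\Psi_a$. The terms of $\Psi$ have the
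required degrees. Since $|\Psi_a|\leq|X_a|$, (\ref{Xa}) and (\ref{sum})
give $\|\Psi\|_\infty\leq A\|G\|_\infty$, where $A$ depends only on $d$
and $p$.

{\em Step 4: The error.}
Let
$$
Z_a=2\Phi_a+\sum_{b:\,\varrho(a,b)>R}\Psi_b .
$$
The orthogonality relations of Step 3 and (\ref{Xa}) show that on the
sphere
\begin{equation}\label{err}
|\Phi+\Psi|^2-|\Phi|^2-|G|^2
=\re\sum_a\langle\Psi_a,Z_a\rangle-\sum_a|X_a-Y_a|^2 .
\end{equation}
By (\ref{loc}) and (\ref{sum}), the last sum has $\|\cdot\|_{(Ln)}$ at
most $C/R^2$.

If $\varrho(a,b)>R$, then $1\leq\omega(z,a)\omega(z,b)/R$ by
(\ref{peetre}). Hence the sum over $b$ in $Z_a(z)$ has norm at most
$C\omega(z,a)/R$, and with (\ref{loc}) we obtain
$$
|Z_a(z)|\leq\frac CR\,\omega(z,a)^{2p+1}.
$$
Define two vector polynomials of degree at most $Ln$ by direct sums over
all pairs $a,b\in\mathcal N$,
$$
V=\bigoplus_{a,b}\omega(a,b)^{s}\,\chi_b\otimes\Psi_a,\qquad
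W=\bigoplus_{a,b}\omega(a,b)^{-s}\,\chi_b\otimes Z_a .
$$
By (\ref{part}), $\langle V,W\rangle=\sum_a\langle\Psi_a,Z_a\rangle$ on
the sphere. By (\ref{peetre}),
$$
\omega(a,b)^s\leq\omega(z,a)^s\omega(z,b)^s,\qquad
\omega(a,b)^{-s}\leq\omega(z,a)^{-s}\omega(z,b)^s .
$$
So the $(a,b)$ components of $V(z)$ and $W(z)$ have norms at most
$$
C\,\omega(z,a)^{-s}\omega(z,b)^{-s}\qquad\text{and}\qquad
\frac CR\,\omega(z,a)^{-2d-1}\omega(z,b)^{-s}
$$
respectively. From (\ref{sum}) we get $\|V\|_\infty\leq C$ and
$\|W\|_\infty\leq C/R$.

Thus the function (\ref{err}) has $\|\cdot\|_{(Ln)}$ at most $C/R$.
Choose $R$ so that $C/R<\eta$, then $K$ as in Step 2, and finally $N$ as
in (\ref{N}). These choices depend only on $d$, $p$ and $\eta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmC}]
We may assume that $k\geq d$. Let $A$ and $L$ be the constants of
Proposition \ref{propComp} for $p=k+2$, and put
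$$
\Lambda=3L,\qquad n_j=\Lambda^j,\qquad\epsilon_j=\Lambda^{-(k+1)j},
\qquad B=2A\Lambda^{k+1}.
$$
Let $N$ be the integer that corresponds to
$\eta=3^{-d}\Lambda^{-2k-2}/(4B^2)$.

We will construct polynomials $\Psi_j:\C^d\to\C^N$ and vector polynomials
$G_j$, $j\geq0$, with the following properties, in which
$\Phi_j=\sum_{i<j}\Psi_i$.
\begin{enumerate}
\item[(i)] The terms of $\Psi_j$ have degrees between $2n_j$ and
$n_{j+1}$, and $\|\Psi_j\|_\infty\leq A\epsilon_j$.
\item[(ii)] $\deg G_j\leq n_j$ and $\|G_j\|_\infty\leq\epsilon_j$.
\item[(iii)] $|\Phi_j|^2+|G_j|^2+\epsilon_{j+1}^2/2=1$ on
$\partial\B_d$.
\end{enumerate}
Begin with $\Phi_0=0$ and the constant $G_0=(1-\epsilon_1^2/2)^{1/2}$.
Suppose that $\Psi_0,\dots,\Psi_{j-1}$ and $G_j$ have been found. Apply
Lemma \ref{lemJet} to each $\Psi_i$, and use the linearity of
$\mathcal T_{K,a}$. For $K\geq k+2$ and $r=r(z,a)$ this gives
\begin{align*}
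\dist\big(\Phi_j(z),J_K(\Phi_j,a)\big)
&\leq\sum_{i<j}A\epsilon_i\Big(\frac{90\,n_{i+1}r}{K}\Big)^K\\
&\leq A\Lambda^{k+1}\epsilon_j\Big(\frac{90\,n_jr}{K}\Big)^K
\sum_{l\geq0}\Lambda^{(k+1-K)l}\\
&\leq B\epsilon_j\Big(\frac{90\,n_jr}{K}\Big)^K .
\end{align*}
So Proposition \ref{propComp} applies, with $n=n_j$, to
$\Phi_j/(B\epsilon_j)$ and $G_j/(B\epsilon_j)$. After multiplying back by
$B\epsilon_j$, we obtain a polynomial $\Psi_j$ satisfying (i), for which
the function $f_j=|\Phi_{j+1}|^2-|\Phi_j|^2-|G_j|^2$ satisfies
$$
\|f_j\|_{(Ln_j)}<\eta B^2\epsilon_j^2=3^{-d}\epsilon_{j+1}^2/4 .
$$
The constant $c_j=(\epsilon_{j+1}^2-\epsilon_{j+2}^2)/2$ lies between
$\epsilon_{j+1}^2/4$ and $\epsilon_{j+1}^2/2$. By Lemma \ref{lemSOS}
there is a vector polynomial $G_{j+1}$, of degree at most
$3Ln_j=n_{j+1}$, such that $|G_{j+1}|^2=c_j-f_j$ on the sphere.
Properties (ii) and (iii) follow for $j+1$, and the induction is
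complete.

By (i), (\ref{bern}) and Cauchy's estimates on the ball of radius
$1+1/n_{j+1}$, the derivatives of $\Psi_j$ of order at most $k$ are
$O(n_{j+1}^k\epsilon_j)=O(\Lambda^{-j})$ on the closed unit ball. Hence
$\Phi=\sum_j\Psi_j$ is holomorphic in $\B_d$ and of class $C^k$ on its
closure. By (ii) and (iii), $|\Phi|=1$ on the sphere. By (\ref{sphere}),
each component of $\Psi_j$ is a sum of at most $n_{j+1}$ homogeneous
polynomials of multiplier norm at most $q_{n_{j+1}}^{1/2}A\epsilon_j$.
Since $k\geq d$, the series also converges in the multiplier norm.

Suppose that $\Phi$ were rational, so that $h\Phi$ is a polynomial for
some nonzero scalar polynomial $h$. For large $j$, $h(\Phi-\Phi_j)$ is
then a polynomial of degree less than $2n_j$. By (i) it vanishes to order
$2n_j$ at the origin, so $\Phi=\Phi_j$. This is impossible, because
$|\Phi_j|<1$ on the sphere by (iii).

Finally, for $0<t<1$ consider
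$$
\Theta_t(z)=\big((1-t^2)^{1/2}z,\;t\Phi(z)\big)\in\C^{d+N}.
$$
This is a nonrational $C^k$ embedding of the closed ball. It has norm one
on the sphere and norm less than one in $\B_d$, so it maps $\B_d$
properly into $\B_{d+N}$. As $t\to0$ it converges to $z\mapsto(z,0)$ in
the $C^k$ norm and in the multiplier norm. This proves the theorem, with
$d+N$ in place of $N$.
\end{proof}

\end{document}
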